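# Guralnick's conjecture on monodromy groups in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a finite simple group of Lie type in characteristic different from $p$, and let $m$ be its minimal permutation degree. We prove that if $S$ is large and is a composition factor of the monodromy group of a cover of curves $X\to Y$ in characteristic $p$, then $X$ has genus at least $c\,m/(\log m)^{13}$. Arbitrary wild ramification is allowed, the constants are absolute, and the bound is sharp up to a power of $\log m$. This proves Guralnick's 2003 conjecture, the positive characteristic analogue of the Guralnick–Thompson conjecture.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p\ge0$. Curves over $k$ are smooth, projective and connected. A *cover* is a finite separable morphism of curves, and its *monodromy group* is the Galois group of its Galois closure. For a finite simple group $S$, let $\mu_k(S)$ be the least genus of a curve $X$ having a cover $X\to Y$ whose monodromy group has $S$ as a composition factor.

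### Previous results

Guralnick and Thompson [GT] conjectured that in characteristic $0$ only finitely many simple groups, other than cyclic and alternating groups, satisfy $\mu_k(S)\le g$. After work of many authors, Frohardt and Magaard [FM] completed the proof. Their theorem also covers tame covers in characteristic $p$, by lifting.

With wild ramification the statement is false: for example, the groups $\mathrm{PSL}_d(p^a)$ occur in genus $0$ [Ab]. Guralnick proposed the following replacement.

**Conjecture** ([Gu, Conjecture 1.6]; see also the survey [Bu]). *Fix $p>0$ and $g$. Only finitely many simple groups $S$ of Lie type in characteristic different from $p$ satisfy $\mu_k(S)\le g$.*

Guralnick reduced the problem to almost simple groups and proved the conjecture for groups of **bounded rank** [Gu, Theorem 1.5]. To my knowledge this is the best previous result. It leaves open the classical groups of unbounded rank, such as $\mathrm{SL}_d(2)$ for odd $p$.

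### New results

Throughout, $S$ is a finite simple group of Lie type in characteristic $r\ne p$. We write $\ell$ for the rank of the ambient algebraic group and $m=m(S)$ for the least index of a proper subgroup of $S$. The letters $c,C$ denote positive absolute constants, which may change from line to line. "$S$ is large" means that $|S|$ exceeds an absolute constant. No constant depends on $p$.

**Theorem A.** *If $S$ is large, then*
$$c\,\frac{m}{(\log m)^{13}}\ \le\ \mu_k(S)\ \le\ C\,m(\log m)^2 .$$

Since $|S|\le m!$, the lower bound proves the conjecture, with a bound on $|S|$ depending only on $g$. The upper bound is an easy consequence of patching.

The proof rests on two further theorems. Suppose a finite group $G$ acts faithfully on a curve $Z$. For a complex $G$-module $M$, let $h(M)$ be the inner product of its character with the (integer-valued) character of $G$ on the first étale cohomology of $Z$.

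**Theorem B.** *Suppose that $G$ has a quasisimple normal subgroup $L$ whose simple quotient $S$ is large. Then every complex $G$-module $M$ with $M^L=0$ satisfies*
$$h(M)\ \ge\ \frac{c\,\dim M}{\ell^{12}\,|\mathrm{Out}(S)|}.$$

**Theorem C.** *If $S$ acts faithfully on a curve of genus $g\ge2$, then $|S|\le C\ell^{12}(g-1)$.*

For comparison, the general substitute for Hurwitz's bound in characteristic $p$ is Henn's bound $8g^3$, which has four exceptional families [He]. The point of Theorem C is that it is linear in $g$ and polynomial in the rank.

### Method

We use the *inertial method* behind the tame–wild principle of Jones and Roberts [JR, §§3.4, 4.2]. An Artin character is a nonnegative combination of the formal Artin characters of inertial subgroups. A linear inequality between conductors can therefore be checked one subgroup at a time, without knowing the ramification filtration. In [JR, §7] this idea is used to compare a field with its Galois closure.

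We add a third term to that comparison: the conductor of a module *in characteristic $r$*. Elements close to the identity in the rank metric make the genus hard to bound from below. The same elements lower the conductor of the third module by even more, and the Grothendieck–Ogg–Shafarevich formula limits how far that conductor can drop.

For tame covers this last constraint is Scott's inequality [Sc], and the idea of using it in the genus problem is taken from [FM]. The reduction in Section 8 follows the general strategy of [Gu].

## 2. Facts about groups of Lie type

Let $q$ be the usual field parameter of $S$. For unitary groups we take $q$ to be the order of the field underlying the natural module. Let $L$ be a quasisimple group with simple quotient $S$, and put $\mathbb F=\overline{\mathbb F}_r$.

**(F1)** We have $|L|\le q^{C\ell^2}$ and $|\mathrm{Out}(S)|\le C\ell\log q$ [KL, Ch. 5]. The group $S$ has at most $q^{C\ell}$ conjugacy classes [FG]. Every nontrivial irreducible character of $L$ has degree at least $q^{c\ell}$ [LS]. In particular $m\ge q^{c\ell}$.

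**(F2)** (Larsen–Tiep [LT, main theorem].) For $\psi\in\mathrm{Irr}(L)$ and $y\in L$,
$$|\psi(y)|\le\psi(1)^{1-c\log|y^L|/\log|L|}.$$
Let $\bar y$ be the image of $y$ in $S$. By (F1), every nontrivial $\psi$ satisfies
$$|\psi(y)|/\psi(1)\le|\bar y^S|^{-c/\ell}.\tag{1}$$

**(F3)** [KL, Ch. 2.] Suppose $\ell>8$. Then $S$ is the quotient by scalars of a group $\hat S=\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$ or $\Omega(V)$, where $V=\mathbb F_q^d$, $\ell<d\le2\ell+1$, and the form, if any, is nondegenerate. In the linear case $\mathrm{Aut}(S)$ is $\mathrm{P\Gamma L}(V)$ extended by inverse transpose. In the other cases it is a subgroup of $\mathrm{P\Gamma L}(V)$.

**(F4)** [LT, Lemma 2.4.] In (F3), let $\hat S^+=\mathrm{SO}(V)$ if $\hat S=\Omega(V)$ and $q$ is odd, and let $\hat S^+=\hat S$ otherwise. If $B\subset V$ is a subspace of dimension $j\le(d-3)/2$, then the orbits on $V\setminus B$ of its pointwise stabilizer in $\hat S^+$ have size at least $q^{d-j-2}$.

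**Lemma 1.** *For large $\ell$, there are a basis $\mathcal B$ of $V$ and a subgroup of $\hat S$ that permutes $\mathcal B$ and has at most $(2j+2)^j$ orbits on $\mathcal B^j$ for each $j\le16$.*

*Proof.* Choose a basis consisting of $e_1,f_1,\dots,e_t,f_t$ and at most two further vectors. If there is a form, take the $(e_i,f_i)$ to be mutually orthogonal hyperbolic pairs, orthogonal to the further vectors. Let $A_t$ permute the indices. It preserves the form and is perfect, so it lies in $\hat S$. It moves any $j$-tuple to one involving only indices at most $j$. ∎

## 3. The transfer principle

Following [JR], call a finite group *$p$-inertial* if it is $P\rtimes\Gamma$, with $P$ a $p$-group and $\Gamma$ cyclic of order prime to $p$. For $p=0$ this means cyclic, with $P=1$. The class is closed under subgroups and quotients.

Let $G$ act faithfully on $Z$, and put $Y=Z/G$. For each branch point $y$, let $G_{y,0}\supseteq G_{y,1}\supseteq\cdots$ be the lower ramification groups at a point above $y$. They are $p$-inertial. For a nonzero finite-dimensional $G$-module $U$ over $\mathbb C$ or $\mathbb F$, and a subgroup $H\le G$, define
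$$a_U(H)=1-\frac{\dim U^H}{\dim U},\qquad 
\varepsilon(U)=2g_Y-2+\sum_y\sum_{i\ge0}\frac{|G_{y,i}|}{|G_{y,0}|}\,a_U(G_{y,i}).\tag{2}$$

For a complex module $M$, Weil's formula [Se, VI §4] gives
$$h(M)=\varepsilon(M)\dim M+2\dim M^G,\qquad h(\mathbb C[G/H])=2g_{Z/H}.\tag{3}$$
The function $h$ is nonnegative and additive. By Frobenius reciprocity it is unchanged by induction from a subgroup.

For a self-dual module $U$ over $\mathbb F$ we have
$$\varepsilon(U)\ \ge\ -2\dim U^G/\dim U.\tag{4}$$
Indeed, $U$ is defined over a finite field of characteristic $r\ne p$ and gives a lisse sheaf away from the branch points. By the Grothendieck–Ogg–Shafarevich formula [Ra], its direct image on $Y$ satisfies $h^1-h^0-h^2=\varepsilon(U)\dim U$. Here $h^0$ and $h^2$ are the dimensions of the invariants and the coinvariants of $U$, and $h^1\ge0$.

**Lemma 2 (transfer).** *Let $U_1,\dots,U_n$ be nonzero $G$-modules, each over $\mathbb C$ or $\mathbb F$. Let $\lambda_1,\dots,\lambda_n$ be real numbers with sum $\eta\ge0$. If $\sum_j\lambda_ja_{U_j}(H)\ge0$ for every $p$-inertial $H\le G$, then*
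$$\sum_j\lambda_j\varepsilon(U_j)\ge-2\eta .$$

*Proof.* The weights in (2) are positive, so the sum is at least $\eta(2g_Y-2)$. ∎

## 4. Modules for inertial groups

All modules in this section are finite-dimensional over $\mathbb F$.

**Lemma 3.** *Let $H=N\rtimes R$, where $r\nmid|N|$ and $R$ is a cyclic $r$-group. Let $W$ be an $H$-module.*

*(a) $\dim\mathrm{End}_H(W)$ is at least the composition length of $W$.*

*(b) Suppose $R_0\le R$ acts trivially on an $H$-submodule $W_0$ with Brauer character $\beta_0$. Then*
$$\dim\mathrm{End}_H(W)\ge\frac{|R_0|}{|H|}\sum_{x\in N}|\beta_0(x)|^2 .$$

*(c) If $D\le N$ acts by scalars on $W$, then $\dim\mathrm{End}_H(W)\ge(\dim W)^2/[H:D]$.*

*Proof.* Let $\rho$ be a simple $N$-module and $R_\rho$ its stabilizer in $R$. As $R_\rho$ is cyclic, $\rho$ extends to an $NR_\rho$-module $\hat\rho$. By Clifford theory the $\rho$-isotypic part of $W$ is $\hat\rho\otimes M_\rho$ for an $R_\rho$-module $M_\rho$, and
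$$\dim\mathrm{End}_H(W)=\sum_\rho\frac{|R_\rho|}{|R|}\dim\mathrm{End}_{R_\rho}(M_\rho).\tag{5}$$

(a) The centralizer of an $n\times n$ matrix has dimension at least $n$. So (5) is at least the sum of $\dim M_\rho$ over representatives of the $R$-orbits. Each composition factor of $W$ contains a full orbit of simple $N$-modules, so this sum is at least the length of $W$.

(b) The $\rho$-isotypic part of $W_0$ is $\hat\rho\otimes M'_\rho$ for a submodule $M'_\rho\subseteq M_\rho$. Suppose $M'_\rho\ne0$. Then $R_0\le R_\rho$. The $r$-group $R_\rho$ fixes a nonzero vector of $M'_\rho$, so $\hat\rho$ embeds in $W_0$. Thus $R_0$ acts trivially on $\hat\rho$, and hence on $M'_\rho$.

Let $v$ generate $R_\rho$ and put $b=[R_\rho:R_0]$. Let $n_j$ be the number of Jordan blocks of $v$ on $M_\rho$ of size at least $j$. Since $(v-1)^b=v^b-1$, we have $n_1+\dots+n_b=\dim M_\rho^{R_0}\ge\dim M'_\rho$. Therefore
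$$\dim\mathrm{End}_{R_\rho}(M_\rho)=\sum_jn_j^2\ge(\dim M'_\rho)^2/b .$$
Substitute this in (5) and use $\sum_\rho(\dim M'_\rho)^2=|N|^{-1}\sum_{x\in N}|\beta_0(x)|^2$.

(c) Take $R_0=1$ and $W_0=W$ in (b), and keep only the terms with $x\in D$. ∎

A $p$-inertial group $P\rtimes\Gamma$ has the form required in Lemma 3, with $R$ the Sylow $r$-subgroup of $\Gamma$. The next lemma is our main local inequality.

**Lemma 4.** *Let $H$ be $p$-inertial, let $W$ be an $H$-module of dimension $w>0$, and let $0<\delta<1/44$. Let $s$ be the number of nonidentity $x\in H$ with $\operatorname{rank}(x-1)\le\delta w$. Then*
$$\frac{\dim\mathrm{End}_H(W)}{w^2}\ \ge\ \frac{1+(1-44\delta)s}{|H|}.$$

*Proof.* If $s=0$, use Lemma 3(c). Assume $s\ge1$, and write $H=P\rtimes\Gamma=N\rtimes R$ with $R\le\Gamma$. Call $x$ *small* if $\operatorname{rank}(x-1)\le\delta w$. Powers and conjugates of small elements are small. Hence the small elements of the cyclic $r$-group $R$ form a subgroup $R_0=\langle u\rangle$. Put $Q=[P,u]$. Both $Q$ and $QR_0$ are normal in $H$.

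*Step 1: $W_0=W^{QR_0}$ has codimension at most $7\delta w$.*

For a complex irreducible character $\rho$ of $P$, consider the average of $\rho(x^{-1}x^u)$ over $x\in P$. By Schur's lemma it is $0$ if $\rho$ is not $u$-invariant. Otherwise it is $|\hat\rho(u)|^2/\rho(1)$, where $\hat\rho$ extends $\rho$ to $P\langle u\rangle$.

In the invariant case, Glauberman's theorem on coprime action [Is, Theorem 13.6] says that $|\hat\rho(u)|$ is the degree of an irreducible character of $C_P(u)$. So it is a power of $p$, as is $\rho(1)$. If the two are equal, then $u$ acts as a scalar and $Q\le\ker\rho$. Consequently the average is at most $\rho(1)/4$ whenever $Q\not\le\ker\rho$.

The Brauer character $\beta$ of $W|_P$ is an ordinary character. Summing over its constituents gives
$$\frac1{|P|}\sum_{x\in P}\beta(x^{-1}x^u)\le w-\tfrac34\operatorname{codim}W^Q .$$
On the other hand, $x^{-1}x^u=(u^{-1})^xu$ is a product of two small elements, so $\operatorname{Re}\beta(x^{-1}x^u)\ge w-4\delta w$. Hence $\operatorname{codim}W^Q\le16\delta w/3$. Since $u$ is small, Step 1 follows.

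*Step 2: counting.*

Let $x$ be small. Its $r$-part is small and is conjugate to some $u'\in R_0$. As $H/N$ is an abelian $r$-group, $x=nu'$ with $n\in N$, and $\operatorname{rank}(n-1)\le2\delta w$. So at least $(1+s)/|R_0|$ elements $n\in N$ satisfy this rank bound. For each of them, the Brauer character of $W_0$ satisfies
$$\operatorname{Re}\beta_0(n)\ge\dim W_0-4\delta w\ge(1-11\delta)w .$$
Lemma 3(b) now gives $\dim\mathrm{End}_H(W)\ge(1+s)(1-22\delta)w^2/|H|$. Finally $(1+s)(1-22\delta)\ge1+(1-44\delta)s$, because $s\ge1$. ∎

**Lemma 5.** *Let $E$ be a module for a finite group $H$ whose image in $\mathrm{PGL}(E)$ is $p$-inertial. If $E^{\otimes3}$ has composition length at most $n$, then $\dim E\le n^{n+2}$.*

*Proof.* We use an elementary fact. An automorphism of an elementary abelian group $A$ has order at most $|A|$, by the Cayley–Hamilton theorem. Passing to the Frattini quotient gives the same bound for a $p'$-automorphism of any $p$-group.

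The module $E$ has length at most $n$. So it suffices to prove $\dim E\le n^{n+1}$ when $E$ is simple. Write $E=\mathrm{Ind}_{H_1}^HE_1$ with $E_1$ simple and primitive. Put $\Omega=H/H_1$ and $e=\dim E_1$. Each $H$-orbit on $\Omega^3$ gives a direct summand of $E^{\otimes3}$, and the diagonal gives $\mathrm{Ind}(E_1^{\otimes3})$. Hence $H$ has at most $n$ orbits on $\Omega^3$, and $E_1^{\otimes3}$ has length at most $n$.

*We show $|\Omega|\le n^n$.* Scalars act trivially on $\Omega$, so $H$ induces a $p$-inertial group on it. Take a maximal chain of blocks $\{\omega\}=B_0\subset\dots\subset B_t=\Omega$. Each $B_i$ is $H_\omega$-invariant, so $t\le n$.

The stabilizer of $B_i$ induces a primitive $p$-inertial group on the $n_i$ translates of $B_{i-1}$ inside $B_i$. The Fitting subgroup of this solvable primitive group is regular and elementary abelian, and the quotient by it is cyclic and acts faithfully on it. So the group has order at most $n_i^2$, and it has at least $n_i$ orbits on triples. Triples in $B_i$ that are conjugate under $H$ are conjugate under the stabilizer of $B_i$. Hence $n_i\le n$, and $|\Omega|=\prod n_i\le n^n$.

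*We show $e\le n$.* Replace $H_1$ by its image in $\mathrm{GL}(E_1)$, and let $D$ be its subgroup of scalars. Write $H_1/D=P\rtimes\Gamma$. The preimage $F$ of $P$ is nilpotent. By primitivity $E_1|_F$ is homogeneous, and since $H_1/F$ is cyclic it is simple.

By primitivity again, abelian normal subgroups of $H_1$ are scalar. If $F$ had class $j\ge3$, the lower central term $\gamma_{j-1}(F)$ would be abelian, normal and noncentral. So $[F,F]\le D$.

Representatives of the elements of $P=F/D$ are therefore eigenvectors for the conjugation action of $F$ on $\mathrm{End}(E_1)$. Their eigencharacters are distinct, by Schur's lemma. Thus $|P|\le e^2$.

Suppose $x\in H_1$ maps to an element of $\Gamma$ centralizing $P$. Then $y\mapsto[y,x]$ is a homomorphism $P\to D$ of order prime to $p$, so it is trivial and $x$ is scalar. Thus $\Gamma$ acts faithfully on $P$, and $|H_1/D|\le|P|^2\le e^4$.

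By Burnside's theorem, every composition factor of $E_1^{\otimes3}$ has dimension at most $|H_1/D|^{1/2}\le e^2$. So $e^3\le ne^2$. ∎

## 5. Proof of Theorem C

Let $S$ act faithfully on a curve $Z$ of genus $g\ge2$, and put $Y=Z/S$. Set
$$\varepsilon_0=\varepsilon(\mathbb C[S])=(2g-2)/|S|>0 .$$
We must show $\varepsilon_0\ge c\ell^{-12}$, so we may assume $\varepsilon_0<1/42$.

Let $e_y$ be the orders of the inertia groups. Since $a_{\mathbb C[S]}(H)=1-1/|H|$, formula (2) and Hurwitz's classical calculation give $g_Y=0$ and $\sum_y(1-1/e_y)\le2$. So there are at most two branch points, or the $e_y$ are $(2,2,e)$, or all $e_y\le6$. Also, by (2), $\varepsilon_0$ is an integer multiple of $1/\operatorname{lcm}(e_y)$.

**Large rank.** Put $b=14^6$ and $W=(V\otimes_{\mathbb F_q}\mathbb F)^{\otimes3}$. Then $U=\mathrm{End}(W)$ is a self-dual $S$-module of dimension $d^6$, and $\dim U^S\le b$ by Lemma 1.

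Assume $d>(2b)^{2b+2}$. Let $H\le S$ be $p$-inertial, and apply Lemmas 3(c), 3(a) and 5 to its preimage in $\hat S$. They give
$$a_U(H)\le1-1/|H|,\qquad\dim U^H\ge2b+1 .$$
Fix a branch point $y$. In (2), use the second inequality for the inertia group at $y$ and the first for all other terms. With (4) this yields
$$-\frac{2b}{d^6}\le\varepsilon(U)\le\varepsilon_0+\frac1{e_y}-\frac{2b+1}{d^6}.$$
Thus $\varepsilon_0+1/e_y\ge d^{-6}$ for every branch point $y$. Either $\varepsilon_0\ge1/(2d^6)$, or all $e_y\le2d^6$. In the second case $\operatorname{lcm}(e_y)\le4d^{12}$. In both cases $\varepsilon_0\ge1/(4d^{12})$.

**Bounded rank.** The remaining groups have absolutely bounded rank. So $S$ has a faithful $\mathbb F$-module of bounded dimension, namely the Lie algebra of the adjoint group.

Let $I=P\rtimes\Gamma$ be an inertia group. By the Fong–Swan theorem, the restriction to $I$ of the Brauer character lifts to an ordinary character, whose kernel $K$ meets $P$ trivially. By Jordan's theorem, $I/K$ has an abelian normal subgroup of index at most an absolute integer $J$. So its irreducible characters have degree at most $J$.

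Let $v>0$ be a jump of the upper ramification filtration of $I$. Since $K\cap P=1$, it is also a jump for $I/K$. So some irreducible character $\psi$ of $I/K$ has Artin conductor $\psi(1)(v+1)$. Conductors are integers [Se, VI §2], so $v\in\frac1B\mathbb Z$, where $B=J!$.

The contribution of $I$ to $\varepsilon_0$ is $\int_{-1}^\infty(1-1/|I^v|)\,dv$. Hence
$$B\varepsilon_0=-2B+\sum_{i=1}^t(1-1/n_i)$$
for some integers $n_i\ge2$, and $t\le6B$ because $\varepsilon_0\le1$. Every infinite sequence in $\mathbb N^t$ has a coordinatewise nondecreasing subsequence. So the possible values of the right side contain no infinite strictly decreasing sequence, and there is a least positive one. Thus $\varepsilon_0\ge c$. ∎

## 6. Character values of automorphisms

For $\alpha\in\mathrm{Aut}(S)$ put $\kappa(\alpha)=[S:C_S(\alpha)]$. If $\alpha\ne1$, then $\kappa(\alpha)\ge m$.

**Lemma 6.** *Let $G$, $L$ and $M\neq0$ be as in Theorem B, and let $\chi$ be the character of $M$. Suppose $x\in G$ induces $\alpha\ne1$ on $S$, and put $\kappa=\kappa(\alpha)$. Then*
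$$\left|\frac{\chi(x)}{\chi(1)}\right|^2\le\min\left\{\frac1m+q^{-c},\ \ q^{C\ell}\kappa^{-1/2}+\kappa^{-c/\ell}\right\}.$$

*Proof.* Take the representation $\pi$ on $M$ to be unitary. The operator $T=|L|^{-1}\sum_{y\in L}\pi(x^y)$ is the orthogonal projection of $\pi(x)$ onto $\mathrm{End}_L(M)$, and it has trace $\chi(x)$. By Cauchy–Schwarz,
$$|\chi(x)|^2\le\chi(1)\operatorname{tr}(T^*T)=\frac{\chi(1)}{|L|}\sum_{y\in L}\chi(x^{-1}x^y).$$
The elements $x^{-1}x^y$ lie in $L$, and their images are uniformly distributed on a subset of $S$ of size $\kappa$. Since $M^L=0$, the bound (1) holds for $\chi|_L$.

For the first estimate, one of these $\kappa$ elements is the identity, and the others have class size at least $m\ge q^{c\ell}$. For the second, at most $q^{C\ell}\kappa^{1/2}$ elements of $S$ have class size at most $\kappa^{1/2}$, by (F1). Apply (1) to the rest. ∎

**Lemma 7.** *Let $\ell$ be large. If $\kappa(\alpha)\le q^{d^{3/2}}$, then $\alpha$ is induced by some $\hat\alpha\in\mathrm{GL}(V)$ with $\operatorname{rank}(\hat\alpha-1)\le4\sqrt d$.*

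*Proof.* Lift $\alpha$ to $\hat S$ using (F3), and let $K$ be its fixed subgroup. On the preimage of $C_S(\alpha)$, the map $x\mapsto x^{-1}x^\alpha$ is a homomorphism to the scalars, with kernel $K$. So
$$[\hat S:K]\le q^{d^{3/2}+1}.\tag{6}$$

Suppose $\hat S=\mathrm{SL}(V)$ and $\alpha\notin\mathrm{P\Gamma L}(V)$. Then there are an invertible matrix $J$ and a field automorphism $\sigma$ with $xJ(x^\sigma)^{\mathsf T}=J$ for all $x\in K$. Given the first $j-1$ rows of $x$, the $j$th row satisfies $j-1$ independent affine equations. Hence $|K|\le q^{d(d+1)/2}$. This contradicts (6), as $|\hat S|\ge q^{d^2-2}$.

So $\alpha$ is induced by a semilinear bijection $\hat\alpha$ of $V$, which commutes with $K$. Put $t=\lceil2\sqrt d\rceil$, and suppose that $v_1,\hat\alpha v_1,\dots,v_t,\hat\alpha v_t$ are linearly independent. An element of $K$ fixing all the $v_i$ also fixes all the $\hat\alpha v_i$. So $[\hat S:K]$ is at least the size of the orbit of the tuple $(\hat\alpha v_i)_i$ under the pointwise stabilizer of the $v_i$ in $\hat S$. By (F4), applied $t$ times, this size is at least $\frac12q^{t(d-2t-1)}$. For large $d$ this contradicts (6).

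Therefore a maximal independent family of this shape spans a subspace $B$ of dimension at most $4\sqrt d$. By maximality, $\hat\alpha v\in B+\mathbb F_qv$ for all $v\notin B$. For $b\in B$ we get $\hat\alpha b=\hat\alpha(b+v)-\hat\alpha v\in B+\mathbb F_qv$ for every $v\notin B$, so $\hat\alpha B=B$.

Now $\hat\alpha$ fixes every line of $V/B$, a space of dimension at least $2$. It follows that $\hat\alpha$ is linear and acts as a scalar on $V/B$. Rescale it so that this scalar is $1$. ∎

## 7. Proof of Theorem B

We may assume $M\ne0$. By (3), $h(M)=\varepsilon(M)\dim M$.

Use bars for images in $\mathrm{Aut}(S)$. Let $\bar Z$ be the quotient of $Z$ by the kernel of $G\to\bar G$, and let $\Lambda=\mathbb C[\bar G]$. Then $a_\Lambda(H)=1-1/|\bar H|$.

The group $S$ acts faithfully on $\bar Z$. Finite automorphism groups of genus one curves are solvable. By Dickson's theorem, the finite nonabelian simple subgroups of $\mathrm{PGL}_2(k)$ are among $A_5$ and the groups $\mathrm{PSL}_2(p^a)$. Since $S$ is large and $r\ne p$, the curve $\bar Z$ has genus at least $2$. Theorem C and (F1) give
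$$\varepsilon(\Lambda)=\frac{2g_{\bar Z}-2}{|\bar G|}\ge\frac{c}{\ell^{12}|\mathrm{Out}(S)|}\ge\frac{c}{\ell^{13}\log q}.\tag{7}$$
It suffices to prove $\varepsilon(M)\ge c\,\varepsilon(\Lambda)$. We will use that $1-a_M(H)$ is the average of $\chi/\chi(1)$ over $H$, where $\chi$ is the character of $M$.

**Case 1: $\log q\ge\ell$.** Then $q$ is large. By Lemma 6, $|\chi(x)|/\chi(1)\le\eta:=Cq^{-c}$ whenever $\bar x\ne1$. Hence $a_M(H)\ge(1-\eta)a_\Lambda(H)$ for all $H$. Lemma 2 gives
$$\varepsilon(M)\ge(1-\eta)\varepsilon(\Lambda)-2\eta .$$
By (7), $\varepsilon(\Lambda)\ge c(\log q)^{-14}$. So $\varepsilon(M)\ge\varepsilon(\Lambda)/2$.

**Case 2: $\log q<\ell$.** Then $\ell$ is large, and $\varepsilon(\Lambda)\ge c\ell^{-14}$ by (7).

The group $\mathrm{Aut}(S)$ acts $\mathbb F_r$-linearly on the matrix algebra $\mathrm{End}_{\mathbb F_q}(V)$. Semilinear maps act by conjugation, and inverse transpose acts by transposition. Define $G$-modules over $\mathbb F$ by
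$$W=\bigl(\mathrm{End}_{\mathbb F_q}(V)\otimes_{\mathbb F_r}\mathbb F\bigr)^{\otimes4},\qquad U=\mathrm{End}(W).$$
For the subgroup in Lemma 1, $U$ is a direct sum of copies of the permutation module on $\mathcal B^{16}$. So $\dim U^G/\dim U\le(34/d)^{16}$, and (4) gives
$$\varepsilon(U)\ge-C\ell^{-16}.\tag{8}$$

Put $\delta=32/\sqrt d$. Call $\alpha\in\mathrm{Aut}(S)$ *small* if $\alpha-1$ has rank at most $\delta\dim W$ on $W$. The ratio $\operatorname{rank}(\alpha-1)/\dim$ is subadditive under tensor products, and it is unchanged by duality and by restriction or extension of scalars. So Lemma 7 shows that every $\alpha$ with $\kappa(\alpha)\le q^{d^{3/2}}$ is small.

Since $q\ge2$ and $\ell$ is large, Lemma 6 now gives an absolute constant $\theta_0\in(0,1)$ with
$$\frac{|\chi(x)|}{\chi(1)}\le\begin{cases}\theta_0&\text{if }\bar x\ne1,\\ \eta:=\ell^{-16}&\text{if }\bar x\text{ is not small.}\end{cases}$$
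Put $\theta=(1+\theta_0)/2$. For large $\ell$ we have $\theta(1-44\delta)\ge\theta_0$.

Let $H\le G$ be $p$-inertial, and let $s$ be the number of small nonidentity elements of $\bar H$. Averaging $\chi$ over $H$ gives
$$a_\Lambda(H)-a_M(H)\le\theta_0\,s/|\bar H|+\eta\,a_\Lambda(H).$$
Lemma 4, applied to $\bar H$, gives
$$a_\Lambda(H)-a_U(H)\ge(1-44\delta)\,s/|\bar H|.$$
Eliminating $s$, we obtain
$$a_M(H)\ \ge\ (1-\theta-\eta)\,a_\Lambda(H)+\theta\,a_U(H).$$
This holds for every $p$-inertial subgroup, so Lemma 2 applies. Together with (8) it yields
$$\varepsilon(M)\ge(1-\theta-\eta)\varepsilon(\Lambda)+\theta\varepsilon(U)-2\eta\ge(1-\theta-\eta)\varepsilon(\Lambda)-C\ell^{-16}.$$
As $\varepsilon(\Lambda)\ge c\ell^{-14}$ and $\ell$ is large, $\varepsilon(M)\ge\frac12(1-\theta)\varepsilon(\Lambda)$. ∎

## 8. Proof of Theorem A

### The lower bound

Let $\beta=c/(\ell^{12}|\mathrm{Out}(S)|)$ be the factor in Theorem B. By (F1), $\beta\ge c(\log m)^{-13}$. Put $\gamma=\max(\mu_k(S),2)$. Since $S$ is large, it suffices to prove
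$$2\gamma+2\ \ge\ \beta(m-1)/4.\tag{9}$$

Consider all covers $X\to Y$ with $g_X\le\gamma$ whose monodromy group $G$ has $S$ as a composition factor. Choose one with $|G|$ minimal and, subject to this, of minimal degree. Let $Z$ be its Galois closure and $\Omega$ the corresponding transitive $G$-set.

If the cover factors nontrivially as $X\to X_1\to Y$, then $S$ is a composition factor of the monodromy group of one of the two steps. Both groups are sections of $G$, and $g_{X_1}\le g_X$. This contradicts minimality, so $G$ is primitive on $\Omega$. Let $N$ be a minimal normal subgroup of $G$. It is transitive.

**Case 1: $N$ is abelian.** Then $N$ is regular, $G/N$ acts faithfully and irreducibly on $N$, and $S$ is a composition factor of $G/N$.

An element $x\in G$ has either $0$ or $|C_N(x)|$ fixed points on $\Omega$. So $a_{\mathbb C[N]}(H)\le a_{\mathbb C[\Omega]}(H)$ for all $H$, where $G$ acts on $N$ by conjugation. Let $g_1,\dots,g_t$ be the genera of the covers of $Y$ given by the orbits on $N\setminus\{1\}$. Lemma 2 and (3) give
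$$(2g_Y-2)+\sum_i(2g_i-2)\le2g_X-2,$$
and hence $\sum_i(g_i-1)\le\gamma$.

Each of these orbits generates $N$, so each of these covers has monodromy group $G/N$. If $t\ge2$, then some $g_i\le1+\gamma/2\le\gamma$, contradicting minimality. So $G/N$ is transitive on $N\setminus\{1\}$, and $g_1\le\gamma+1$.

We now use Hering's theorem [Li, Appendix 1]. With finitely many exceptions, a nonsolvable finite linear group that is transitive on nonzero vectors has a quasisimple normal subgroup $L$, of type $\mathrm{SL}$, $\mathrm{Sp}$ or $G_2$, which is itself transitive and has solvable quotient. Here the simple quotient of $L$ must be $S$.

Apply Theorem B to $G/N$ acting on $Z/N$, with $M$ the space of functions of sum zero on $N\setminus\{1\}$. Proper subgroups of $L$ have index at least $m$, so $\dim M\ge m-1$. Thus $2\gamma+2\ge2g_1\ge h(M)\ge\beta(m-1)$, which proves (9).

**Case 2: $N=T_1\times\dots\times T_t$, with the $T_i$ isomorphic nonabelian simple groups.** Choose $J\subseteq\{1,\dots,t\}$ of minimal size such that $N^J=\prod_{i\notin J}T_i$ is intransitive on $\Omega$. This condition says that a point stabilizer in $N$ does not surject onto $\prod_{i\in J}T_i$. A subgroup of a product of perfect groups that surjects onto every pair of factors is the whole product [Ri, Lemma 3.3]. Hence $|J|\in\{1,2\}$.

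Let $\Delta$ be the set of $N^J$-orbits, $G_J$ the setwise stabilizer of $J$, and $M$ the $G_J$-module of functions of sum zero on $\Delta$. By minimality of $J$, each $T_j$ with $j\in J$ is transitive on $\Delta$. So $M^{T_j}=0$ for $j\in J$, and $\dim M\ge4$.

View $M$ inside $\mathbb C[\Omega]$. Each of its irreducible $N$-constituents is nontrivial on exactly the factors indexed by $J$. So the translates of $M$ under $G/G_J$ are independent, and $\mathrm{Ind}_{G_J}^GM\subseteq\mathbb C[\Omega]$. Computing $h(M)$ for the action of $G_J$ on $Z$, we get
$$h(M)\le2g_X\le2\gamma.\tag{10}$$
Put $Y'=Z/G_J$. By (2) and (3), $h(M)\ge(2g_{Y'}-2)\dim M$. Hence $g_{Y'}\le1+\gamma/4\le\gamma$.

*We claim that $T_1\cong S$.* Suppose not. The centralizer $C_G(N)$ is trivial or isomorphic to $N$. The kernel of the action of $G$ on $\{1,\dots,t\}$ is solvable modulo $NC_G(N)$, because $\mathrm{Out}(T_1)$ is solvable (Schreier's conjecture, a consequence of the classification). So $S$ is a composition factor of the group induced on $\{1,\dots,t\}$.

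In that group, the kernel of the action on the translates of $J$ has exponent at most $2$. Thus $S$ is a composition factor of the monodromy group of $Y'\to Y$, which is a quotient of $G/N$. This contradicts minimality and proves the claim. In particular $\dim M\ge m-1$.

If $G_J$ normalizes some $T_j$ with $j\in J$, then Theorem B and (10) give (9).

Otherwise we may take $J=\{1,2\}$, and $G_1=N_{G_J}(T_1)$ has index $2$ in $G_J$. Put $M'=\mathrm{Ind}_{G_1}^{G_J}(M|_{G_1})$. Theorem B for $G_1$ gives $\varepsilon(M')\ge\beta/2$.

The groups $T_1$ and $T_2$ commute and are transitive on $\Delta$, so both are regular. After identifying them suitably with $S$,
$$M|_{T_1\times T_2}=\bigoplus_{1\ne\psi\in\mathrm{Irr}(S)}\psi\boxtimes\bar\psi .$$
An element $x\in G_J\setminus G_1$ permutes these summands. On a summand that it stabilizes, it interchanges the two tensor factors. So it acts there as $v\otimes w\mapsto Bw\otimes Av$ with $A,B$ unitary, and its trace $\operatorname{tr}(AB)$ has absolute value at most $\psi(1)$. By (F1), the character $\chi$ of $M$ therefore satisfies
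$$|\chi(x)|\le\sum_{\psi\ne1}\psi(1)\le\eta\,\chi(1),\qquad\eta=q^{-c\ell}.$$

The normalized character of $M'$ equals $\chi/\chi(1)$ on $G_1$ and vanishes outside $G_1$. If $H\le G_1$, then $a_M(H)=a_{M'}(H)$. For any other $H\le G_J$ we have $a_{M'}(H)\ge1/2$ and $a_M(H)\ge a_{M'}(H)-\eta/2$. In both cases $a_M(H)\ge(1-\eta)a_{M'}(H)$. Lemma 2 gives
$$\varepsilon(M)\ge(1-\eta)\beta/2-2\eta\ge\beta/4,$$
since $\eta/\beta\to0$ as $|S|\to\infty$. With (10), this proves (9).

### The upper bound

The group $S$ is generated by its elements of order $r$, and hence by $s\le\log_2|S|$ of them. By (F1), $s\le C(\log m)^2$.

A finite group generated by $s$ elements of order prime to $p$ is the Galois group of a tame cover of $\mathbb P^1_k$ with at most $2s$ branch points. This is the standard construction by patching cyclic covers [Ha, §§3–4]. Take the quotient of such an $S$-cover by a subgroup of index $m$. It has monodromy group $S$, and by Riemann–Hurwitz its genus is at most $sm$. ∎

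## References

- [Ab] S. S. Abhyankar, *Nice equations for nice groups*, Israel J. Math. 88 (1994).
- [Bu] T. C. Burness, *Simple groups, fixed point ratios and applications*, arXiv:1707.03564.
- [FG] J. Fulman and R. Guralnick, *Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements*, Trans. Amer. Math. Soc. 364 (2012).
- [FM] D. Frohardt and K. Magaard, *Composition factors of monodromy groups*, Ann. of Math. 154 (2001), 327–345.
- [GT] R. Guralnick and J. Thompson, *Finite groups of genus zero*, J. Algebra 131 (1990), 303–341.
- [Gu] R. Guralnick, *Monodromy groups of coverings of curves*, in *Galois Groups and Fundamental Groups*, MSRI Publ. 41, 2003.
- [Ha] D. Harbater, *Patching and Galois theory*, in the same volume.
- [He] H.-W. Henn, *Funktionenkörper mit großer Automorphismengruppe*, J. Reine Angew. Math. 302 (1978).
- [Is] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.
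- [JR] J. W. Jones and D. P. Roberts, *The tame-wild principle for discriminant relations for number fields*, arXiv:1208.5806.
- [KL] P. Kleidman and M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge Univ. Press, 1990.
- [Li] M. Liebeck, *The affine permutation groups of rank three*, Proc. London Math. Soc. 54 (1987).
- [LS] V. Landazuri and G. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).
- [LT] M. Larsen and P. H. Tiep, *Uniform character bounds for finite classical groups*, Ann. of Math. 200 (2024); arXiv:2403.09046.
- [Ra] M. Raynaud, *Caractéristique d'Euler–Poincaré d'un faisceau et cohomologie des variétés abéliennes*, Séminaire Bourbaki, exp. 286.
- [Ri] K. Ribet, *On $l$-adic representations attached to modular forms*, Invent. Math. 28 (1975).
- [Sc] L. Scott, *Matrices and cohomology*, Ann. of Math. 105 (1977).
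- [Se] J.-P. Serre, *Local Fields*, Springer, 1979.
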